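\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\fpmod}{mod}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
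\newcommand{\bS}{\mathbb{S}}

\begin{document}
\title{Negative self-extensions and the absence of t-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field, we construct a finite dimensional graded algebra $A$, smooth as a dg algebra, such that every non-zero object of $D^b(A)$ has a non-zero self-extension of negative degree and one of positive degree. These degrees can be forced to lie arbitrarily far from zero. We also show that $D^b(A)$ has no semiorthogonal decompositions. Hence its only t-structures and co-t-structures, bounded or not, are the two trivial ones. The category $D^b(A)$ is admissible in the bounded derived category of an ordinary finite dimensional algebra and in that of a smooth projective variety. Thus a non-zero admissible subcategory can avoid the heart of every t-structure of the ambient category.
\end{abstract}
\maketitle

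\section{Introduction}

Much of what is known about a triangulated category is obtained by finding an abelian category inside it and assembling the remaining objects from there. The tool for doing so is the notion of a t-structure \cite{BBD}. Derived categories of rings and varieties come with a standard t-structure, and silting theory provides many others (see e.g.\ \cite{KY}). In an unbounded derived category, t-structures can be generated at will by compact objects. The difficulty is to make them restrict to the small objects. For coherent rings, Marks and Zvonareva \cite{MZ} determined when an intermediate, compactly generated t-structure does so, and they showed that all intermediate t-structures of the bounded derived category arise in this way.

Decomposing a derived category into semiorthogonal pieces leads from rings and varieties to smooth and proper dg algebras. These have no standard t-structure, and it is not clear that they have any. The known obstructions to bounded t-structures detect singularities or negative K-theory \cite{AGH,N,BCMPZ}, and they do not apply to admissible subcategories of smooth projective varieties. Kuznetsov, Liu and Perry ask whether such a subcategory always has a bounded t-structure \cite[Question 1.1]{KLP}. They prove that the answer is positive in many cases, including almost all known phantom categories and a category which, by work of Haiden and Wu \cite{HW}, has no stability condition. For those phantoms they deduce the existence of a generator without negative self-extensions, answering a question of Antieau.

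Behind these problems lies a more basic one. Objects of a heart have no negative self-extensions. The same holds for exceptional objects, for spherical and point-like objects of non-negative dimension, and for the objects parametrised by the classical moduli stacks of complexes \cite{L,TV}. Does a non-zero smooth and proper category contain at least one non-zero object with this property?

In this paper, we show that it need not, and that it need not have any non-trivial t-structure either.

\begin{theorem*}[see Theorem \ref{thm ext}, Corollary \ref{cor trivial} and Theorem \ref{thm geom}]
Let $\Bbbk$ be a field and $r\geq 1$. There is a finite dimensional graded $\Bbbk$-algebra $A$ with two simple modules, smooth as a dg algebra, such that $\cT=D^b(A)$ has the following properties.
\begin{enumerate}
\item Every non-zero object $E$ of $\cT$ satisfies $\Hom(E,E[n])\neq 0$ for some $n\leq -r$ and for some $n\geq r$.
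\item The only t-structures and the only co-t-structures in $\cT$ are $(0,\cT)$ and $(\cT,0)$.
\item $\cT$ is an admissible subcategory of $D^b(\fpmod(\Lambda))\simeq D^b(\coh(X))$ for an ordinary finite dimensional algebra $\Lambda$ of finite global dimension and a smooth projective variety $X$.
\end{enumerate}
\end{theorem*}

Part (1) alone gives a negative answer to the question of Kuznetsov, Liu and Perry, and to Antieau's question for general admissible subcategories. It excludes much more than a bounded t-structure. No non-zero object of $\cT$ becomes a module or a sheaf under any fully faithful triangle functor, and $\cT$ contains no copy of the perfect derived category of a non-zero ring (see Corollary \ref{cor rings}). Part (2) covers unbounded and degenerate t-structures as well, and in particular semiorthogonal decompositions. In the language of \cite{MZ}, no non-trivial compactly generated t-structure in $D(A)$ restricts to $D^b(A)$ (see Corollary \ref{cor restrict}). Nevertheless, $A$ is a smooth and proper degeneration of $\Bbbk\times\Bbbk$ (see Example \ref{ex family}).

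The algebra is defined in Section \ref{rotating}. It has three families of arrows and quadratic monomial relations. Algebras of this kind on two vertices go back to Green and Happel \cite{H}; see \cite{LY} for their recollements and \cite{O2} for dg versions. With a single arrow in each family one obtains the gentle algebra in \cite{HW}, which comes from Bondal's quiver \cite{Ku}. We take many arrows in each of many degrees. A reflection functor in the sense of \cite{BGP} then yields an autoequivalence which rotates the three families. It attaches to every object a sequence $(N_j)_{j\in\mathbb{Z}}$ of graded vector spaces, whose dimensions first fall and then rise exponentially. This behaviour is familiar from Auslander--Reiten orbits over wild hereditary algebras (see \cite{Ke}).

In Section \ref{finding}, a dimension count shows that self-extensions appear wherever the falling and the rising part of the sequence meet. Different cohomological degrees may turn at different values of $j$, and the main work is to show that some meeting point is not hidden by larger contributions from nearby degrees. In Section \ref{stable}, a coarser count and an infinite descent rule out semiorthogonal decompositions. Section \ref{connections} contains the passage to ordinary algebras and varieties, together with the applications.

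\section{Preliminaries}

\subsection{Notation.}
We fix a field $\Bbbk$. Complexes are cohomological, with $V[1]^d=V^{d+1}$, and the Koszul sign rule is in force. We write $\cV$ for the dg category of complexes of finite total dimension, $V^*$ for the graded dual, and $\Fib(\phi)=\Cone(\phi)[-1]$. In a triangulated category we put $\Ext^n(E,E')=\Hom(E,E'[n])$.

For a dg algebra $A$, let $D(A)$ be the derived category of left dg modules, and let $D^b(A)$ be the subcategory of modules with finite dimensional total cohomology. Graded algebras are viewed as dg algebras with zero differential. We call $A$ {\bf proper} if it lies in $D^b(A)$, and {\bf smooth} if it is perfect as a bimodule. For smooth and proper $A$, the category $D^b(A)$ consists of the perfect modules, and it is {\bf saturated}: every cohomological functor $F$ from $D^b(A)$ to vector spaces with $\sum_n\dim F(E[n])<\infty$ for all $E$ is representable (see \cite[Theorem 1.3]{BV} and \cite{TV}). In particular, there is a {\bf Serre functor} $\bS$, with
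\[
\Ext^n(E',\bS E)\cong\Ext^{-n}(E,E')^*.
\]
A triangulated subcategory is {\bf admissible} if its inclusion has both adjoints. A saturated triangulated subcategory of a category with finite dimensional total $\Ext$-spaces is admissible \cite{BK}.

\subsection{t-structures.}
We follow the conventions of \cite{MZ}. Let $\cX$ and $\cY$ be strict full subcategories of a triangulated category $\cT$, closed under summands. Suppose that $\Hom(\cX,\cY)=0$ and that each object $E$ fits into a triangle $X\to E\to Y\to X[1]$ with $X\in\cX$ and $Y\in\cY$. Then $(\cX,\cY)$ is a {\bf t-structure} if $\cX[1]\subseteq\cX$, and a {\bf co-t-structure} if $\cX[-1]\subseteq\cX$. It is {\bf stable} if both inclusions hold; this is the same as a semiorthogonal decomposition. It is {\bf trivial} if $\cX=0$ or $\cY=0$. The {\bf heart} of a t-structure is $\cX\cap\cY[1]$.

\begin{lemma}\label{lem stable}
If every non-zero object of $\cT$ has a non-zero self-extension of negative (respectively, positive) degree, then every t-structure (respectively, co-t-structure) in $\cT$ is stable.
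\end{lemma}

\begin{proof}
For a t-structure, each $X\in\cX$ lies in a triangle $X'[1]\to X\to H\to X'[2]$ with $X'\in\cX$ and $H$ in the heart. As $H$ has no negative self-extensions, it vanishes, so $\cX=\cX[1]$. For a co-t-structure, each $Y\in\cY$ lies in a triangle $H\to Y\to Y'[1]\to H[1]$ with $Y'\in\cY$ and $H\in\cX[1]\cap\cY$. As $H$ has no positive self-extensions, it vanishes, so $\cY=\cY[1]$.
\end{proof}

\subsection{Adjoining morphisms.}
We use a variant of the gluing of dg categories in \cite[Section 4]{KL}. Let $F,G\colon\cK\to\cV$ be dg functors. The dg category $\cK\langle F\to G\rangle$ has as objects the pairs $(E,\phi)$, where $E\in\cK$ and $\phi\colon FE\to GE$ is a chain map. A morphism $(E,\phi)\to(E',\phi')$ of degree $n$ consists of $f\in\cK(E,E')^n$ and a linear map of degree $n$ of the form
\[
\begin{pmatrix}F(f)[1]&0\\ h&G(f)\end{pmatrix}\colon \Cone(\phi)=FE[1]\oplus GE\longrightarrow FE'[1]\oplus GE'=\Cone(\phi').
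\]
Differentials and compositions are taken in $\cK$ and in $\cV$. Thus $\Cone$ and $\Fib$ are dg functors from $\cK\langle F\to G\rangle$ to $\cV$, and so is every dg functor defined on $\cK$. Writing $\cK'=\cK\langle F\to G\rangle$, we have a long exact sequence
\begin{equation}\label{les}
H^n\cK'(E,E')\longrightarrow H^n\cK(E,E')\overset{\delta}{\longrightarrow}\Hom^n(H^*FE,H^*GE')\longrightarrow H^{n+1}\cK'(E,E'),
\end{equation}
where $\delta(f)=\pm(G(f)\phi-\phi'F(f))$. By the five lemma and Yoneda's lemma, a closed morphism $(f,h)$ of degree zero is invertible in $H^0\cK'$ as soon as $f$ is invertible in $H^0\cK$.

For a finite dimensional graded vector space $U$ we put $U^\vee=U^*[-1]$.

\begin{lemma}\label{lem adjoin}
Let $F,G,G'\colon\cK\to\cV$ be dg functors.
\begin{enumerate}
\item There is an isomorphism $\cK\langle G\to G'\rangle\langle F\to\Fib\rangle\cong\cK\langle F\to G\rangle\langle\Cone\to G'\rangle$. If $(E,\gamma,\psi)$ corresponds to $(E,\alpha,\chi)$, then, up to signs, $\alpha$ is the component of $\psi$ in $GE$, and $\gamma$ is the restriction of $\chi$ to $GE$.
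\item Adjunction gives an isomorphism $\cK\langle F\to U\otimes G[1]\rangle\cong\cK\langle U^\vee\otimes F\to G\rangle$.
\item Let $\Phi\colon\cK\to\cK_1$ be a quasi-equivalence, let $F_1,G_1\colon\cK_1\to\cV$ be dg functors with $F=F_1\Phi$, and let $\iota\colon G\to G_1\Phi$ be a natural quasi-isomorphism. Then $(E,\phi)\mapsto(\Phi E,\iota\phi)$ is a quasi-equivalence $\cK\langle F\to G\rangle\to\cK_1\langle F_1\to G_1\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$: On both sides, an object amounts to $E\in\cK$ and a lower triangular differential on $FE[1]\oplus GE\oplus G'E[-1]$ whose diagonal consists of the given differentials. A morphism amounts to $f$ and a lower triangular map whose diagonal is induced by $f$.

$(2)$: The construction depends only on the dg bimodule $\Hom(F-,G-)$.

$(3)$: The functor induces quasi-isomorphisms of morphism complexes by \eqref{les}. Given $(E_1,\phi_1)$, choose a homotopy equivalence $f\colon\Phi E\to E_1$. Quasi-isomorphisms in $\cV$ are homotopy equivalences, so there is $\phi$ such that $G_1(f)\iota\phi$ is homotopic to $\phi_1F_1(f)$. A homotopy extends $f$ to a homotopy equivalence $(\Phi E,\iota\phi)\to(E_1,\phi_1)$.
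\end{proof}

\section{Rotating a graded algebra}\label{rotating}

Fix integers $w\geq1$ and $m\geq 2$, and put
\[
I=\{-w,-w+1,\dots,w+1\},\qquad J=|I|=2w+2.
\]
Let $U$ be a graded vector space of dimension $m$ in each degree $i\in I$, and zero in the other degrees. Since $I=1-I$, we can fix an isomorphism $U^\vee\cong U$.

Let $A$ be the graded algebra given by the following quiver with relations. There are two vertices $1$ and $2$, and three families of arrows
\[
a\colon 1\to 2,\qquad b\colon 2\to 1,\qquad c\colon 1\to 2,
\]
each of which is a homogeneous basis of a copy of $U$. The relations are
\[
ba=0\quad\text{and}\quad cb=0\qquad\text{for all arrows $a,b,c$ in the respective families,}
\]
where paths are composed like maps. The trivial paths and the paths $a,b,c,ab,bc,abc$ form a basis. In particular, $A$ is finite dimensional.

We next describe a dg model of $D^b(A)$. Denote the two projections $\cV\times\cV\to\cV$ by $M_0$ and $M_{-1}$, and put
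\[
\cA=(\cV\times\cV)\langle U\otimes M_0\to M_{-1}\rangle\langle M_0\to U\otimes M_{-1}[1]\rangle.
\]
We call the two adjoined maps $\alpha$ and $\gamma$; the order in which they are adjoined is irrelevant. On $\cA$ we have the dg functors $M_1=\Cone(\alpha)$ and $M_{-2}=\Fib(\gamma)$. Finally, we put
\[
\cC=\cA\langle U\otimes M_1\to M_{-2}\rangle
\]
and call the last adjoined map $\psi$. For $E,E'\in\cC$, the complex $\cA(E,E')$ is formed after forgetting $\psi$.

\begin{lemma}\label{lem model}
The dg algebra $A$ is smooth and proper, and $H^0\cC\simeq D^b(A)$.
\end{lemma}

\begin{proof}
This is the usual Koszul duality for quadratic monomial algebras (see \cite[Chapters 2--4]{LV}). Let $C$ be the coalgebra over $\Bbbk\times\Bbbk$ spanned by the trivial paths and the paths $a,b,c,ba,cb,cba$. Each arrow is placed one degree lower, and the coproduct is deconcatenation. The cobar construction $B$ of $C$ is the dg path algebra with arrows $a,b,c,[ba],[cb],[cba]$, whose differential splits a bracket in all possible ways. The part of $B$ lying over a path with $l$ occurrences of $ba$ or $cb$ is a tensor product of $l$ acyclic two-term complexes. Hence the projection $B\to A$ is a quasi-isomorphism. The twisted tensor product $B\otimes C\otimes B$ is a finite semi-free resolution of the bimodule $B$, so $A$ is smooth.

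An object of $\cC$ is the same as a finite dimensional dg $B$-module, with $M_0$ at the vertex $1$ and $M_{-1}$ at the vertex $2$. Indeed, up to adjunction and signs, $\alpha$ and $\gamma$ are the actions of the arrows $a$ and $c$, and the four components of $\psi$ are the actions of $b$, $[ba]$, $[cb]$ and $[cba]$. In the same way, $\cC(E,E')$ is the twisted convolution complex
\[
\Hom_{\Bbbk\times\Bbbk}(C\otimes E,E')=\Hom_B(B\otimes C\otimes E,E').
\]
As $B\otimes C\otimes E$ is a semi-free resolution of $E$, we get a fully faithful functor $H^0\cC\to D^b(B)\simeq D^b(A)$. Every object of $D^b(A)$ is a summand of a finite dimensional semi-free $A$-module $P$. The corresponding idempotent lifts to the finite dimensional algebra of chain endomorphisms of $P$. So the object is represented by a finite dimensional module, and the functor is dense.
\end{proof}

From now on we identify $H^0\cC$ with $\cT:=D^b(A)$.

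\begin{proposition}\label{prop rotation}
There is a quasi-equivalence $\rho\colon\cC\to\cC$ with $M_{-1}\rho=M_0$ and $M_0\rho=M_1$, together with a natural quasi-isomorphism $\iota\colon M_{-1}\to M_{-2}\rho$.
\end{proposition}

\begin{proof}
Let $\cK$ be the dg category of triples $(M_0,M_{-1},\alpha)$. By parts (1) and (2) of Lemma \ref{lem adjoin},
\begin{align*}
\cC&\cong\cK\langle U\otimes M_1\to M_0\rangle\langle M_2\to U\otimes M_{-1}[1]\rangle\\
&\cong\cK\langle U\otimes M_1\to M_0\rangle\langle U\otimes M_2\to M_{-1}\rangle.
\end{align*}
Here the first adjoined map is the component $\alpha'\colon U\otimes M_1\to M_0$ of $\psi$, and $M_2=\Cone(\alpha')$.

Let $\cK_1$ be the dg category of triples $(M_0,M_1,\gamma')$ with $\gamma'\colon M_1\to U\otimes M_0[1]$. Define $\Phi\colon\cK\to\cK_1$ by $\Phi(M_0,M_{-1},\alpha)=(M_0,\Cone(\alpha),\pi)$, where $\pi$ is the canonical projection. On morphisms, $\Phi$ is given by the dg functors $M_0$ and $\Cone$, with zero off-diagonal entry. The complex $\cK_1(\Phi E,\Phi E')$ is the fibre of the chain map
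\[
\Hom(M_0,M_0')\oplus\Hom(M_1,M_1')\longrightarrow\Hom(M_1,U\otimes M_0'[1]),\qquad (f,g)\mapsto(1\otimes f)[1]\,\pi-\pi'g.
\]
This map is surjective, and its kernel is $\cK(E,E')$. So $\Phi$ induces quasi-isomorphisms of morphism complexes. Moreover, $(M_0,M_1,\gamma')$ is homotopy equivalent to the image under $\Phi$ of $M_0$ and $\Fib(\gamma')$, equipped with the inclusion $U\otimes M_0\to\Fib(\gamma')$. Thus $\Phi$ is a quasi-equivalence.

The inclusion $\iota\colon M_{-1}=\ker(\pi)\to\Fib(\pi)$ is a natural quasi-isomorphism. Applying Lemma \ref{lem adjoin}(3) twice, we obtain a quasi-equivalence
\[
\cC\longrightarrow\cK_1\langle U\otimes M_1\to M_0\rangle\langle U\otimes M_2\to\Fib(\gamma')\rangle.
\]
The target is $\cC$ with all indices raised by one.
\end{proof}

For $E\in\cT$ and $j\in\mathbb{Z}$, we define the graded vector space
\[
N_j(E)=H^*M_0(\rho^jE).
\]
It agrees with $H^*M_j(E)$ for $-2\leq j\leq 2$. If $E\neq0$, no two consecutive $N_j(E)$ vanish, since $\rho^jE\neq0$. The cone defining $M_1(\rho^jE)$ gives a long exact sequence
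\begin{equation}\label{helix}
(U\otimes N_j)^D\longrightarrow N_{j-1}^D\longrightarrow N_{j+1}^D\longrightarrow(U\otimes N_j)^{D+1}.
\end{equation}
It turns out that the Serre functor moves this sequence by six steps.

\begin{proposition}\label{prop serre}
For all $E\in\cT$ and $j\in\mathbb{Z}$, we have $N_j(\bS E)\cong N_{j+6}(E)$ as graded vector spaces.
\end{proposition}

\begin{proof}
Let $S_1$ and $S_2$ be the objects with $(M_0,M_{-1})=(\Bbbk,0)$ and $(0,\Bbbk)$, respectively, and with all three structure maps zero. The construction of $\rho$ gives $\rho S_2=S_1$.

We have $\cA(E,S_1)=\Hom(M_0E,\Bbbk)$ and $M_{-2}S_1=\Bbbk$. So $\cC(E,S_1)$ is the fibre of the map $\Hom(M_0E,\Bbbk)\to\Hom(U\otimes M_1E,\Bbbk)$ dual to $\alpha'$. Hence $\Ext^{-n}(E,S_1)^*\cong N_2^n(E)$.

Similarly, $\cA(S_2,\rho E)=M_0E$ and $M_1S_2=\Bbbk$. So $\cC(S_2,\rho E)$ is the fibre of a map $M_0E\to\Hom(U,M_{-2}\rho E)$. By the last sentence of Lemma \ref{lem adjoin}(1), this map is, up to sign, the composition of $\gamma\colon M_0E\to U\otimes M_{-1}E[1]\cong\Hom(U,M_{-1}E)$ with the quasi-isomorphism induced by $\iota$. Hence $\Ext^n(S_2,\rho E)\cong N_{-2}^n(E)$, and therefore $\Ext^n(S_1,E)\cong N^n_{-4}(E)$.

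For $S=\rho^{-j-4}S_1$ we conclude that
\[
N_j^n(\bS E)\cong\Ext^n(S,\bS E)\cong\Ext^{-n}(E,S)^*\cong N_{j+6}^n(E).\qedhere
\]
\end{proof}

\section{Finding self-extensions}\label{finding}

For an object $E$ we use the abbreviations
\[
n_j(d)=\dim N_j^d(E),\qquad x_j(D)=\sum_{i\in I}n_j(D-i),\qquad z_j(D)=\sum_{g\in I+I}n_j(D-g).
\]
The same numbers for an object $E'$ carry a prime. Note that $\dim(U\otimes N_j)^D=m\,x_j(D)$, that $I\subseteq I+I$, and that $I+I$ has fewer than $2J$ elements. The sequence \eqref{helix} gives
\begin{align}
m\,x_j(D)&\leq n_{j-1}(D)+n_{j+1}(D-1),\label{ineq1}\\
n_{j+1}(D)&\leq n_{j-1}(D)+m\,x_j(D+1).\label{ineq2}
\end{align}

The next lemma says that there are extensions from $E$ to $E'$ if the sequence of $E$ is rising near one degree while that of $E'$ is falling near another.

\begin{lemma}\label{lem count}
Let $E,E'\in\cT$ and $D,D'\in\mathbb{Z}$ with $\Ext^{D'-D+1}(E,E')=0$. Then for every $j\in\mathbb{Z}$ at least one of the following holds.
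\begin{itemize}
\item[(i)] $4z_j(D)\geq m\,x_{j+1}(D)$;
\item[(ii)] $4z'_j(D')\geq m\,x'_{j-1}(D')$;
\item[(iii)] $4x'_{j+1}(D')\geq m^2x'_{j-1}(D')$.
\end{itemize}
\end{lemma}

\begin{proof}
Applying $\rho^j$, we may assume that $j=0$. Put $n=D'-D$. A class $f\in H^n\cA(E,E')$ induces maps $f_l\colon N_l\to N_l'$ of degree $n$ for $-2\leq l\leq1$. Up to sign, they commute with the maps $U\otimes N_0\to N_{-1}$ and $U\otimes N_{-1}\to N_{-2}$ in \eqref{helix}. By \eqref{les} and the hypothesis, the map
\[
\delta\colon H^n\cA(E,E')\longrightarrow\Hom^n(U\otimes N_1,N'_{-2}),\qquad\delta(f)=\pm\big(f_{-2}\psi-\psi'(1\otimes f_1)\big),
\]
is surjective. Let $R$ be the kernel of the composition
\[
(U\otimes N_1)^D\overset{\psi}{\longrightarrow}N_{-2}^D\longrightarrow N_0^D.
\]
Then $f\mapsto\delta(f)|_R$ is a surjection onto $\Hom(R,(N'_{-2})^{D'})$. We bound its rank.

By exactness, $\psi(R)$ lies in the image of $(U\otimes N_{-1})^D$. So $\delta(f)|_R=0$ provided that $f_1$ vanishes on $N_1^{D-i}$ and $f_{-1}$ vanishes on $N_{-1}^{D-i}$ for all $i\in I$. The condition on $f_1$ consists of at most $x_1(D)x_1'(D')$ linear equations. A further $z_0(D)z_0'(D')$ equations make $f_0$ vanish on $N_0^{D-g}$ for all $g\in I+I$. Once they hold, the restriction of $f_{-1}$ to $N_{-1}^{D-i}$ factors through the cokernel of $(U\otimes N_0)^{D-i}\to N_{-1}^{D-i}$, which embeds into $N_1^{D-i}$. Hence at most $x_1(D)x'_{-1}(D')$ more equations make these restrictions vanish. It follows that
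\[
\dim R\cdot n'_{-2}(D')\leq x_1(D)\big(x_1'(D')+x'_{-1}(D')\big)+z_0(D)z_0'(D').
\]

Suppose that (i) and (ii) fail, and put $x=x_1(D)>0$ and $x'=x'_{-1}(D')$. Then $\dim R\geq mx-n_0(D)\geq\frac34mx$. By \eqref{ineq1}, also $n'_{-2}(D')\geq mx'-n_0'(D'-1)\geq\frac34mx'$. Thus
\[
\tfrac{9}{16}m^2xx'\leq x\big(x_1'(D')+x'\big)+\tfrac1{16}m^2xx'.
\]
So $x_1'(D')\geq(\frac12m^2-1)x'\geq\frac14m^2x'$, which is (iii).
\end{proof}

We now come to the main theorem. The idea is to follow the largest rising contribution backwards in $j$, until it disappears beneath a larger falling one. Serre duality shows that this happens within seven steps. If there were no negative self-extensions, Lemma \ref{lem count} would then force a falling contribution to stay close by at every later step, even after all of them have died out.

\begin{theorem}\label{thm ext}
Let $r\geq1$, $w=4r+16$ and $m=(8J)^9$. Then every non-zero $E\in\cT$ satisfies $\Ext^n(E,E)\neq0$ for some $n\leq-r$ and for some $n\geq r$.
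\end{theorem}

\begin{proof}
Suppose that $E\neq0$ and $\Ext^n(E,E)=0$ for all $n\leq-r$. Positive degrees are treated at the end. Put $s=r+1$ and $\epsilon=(8J)^{-7}$, so that $\epsilon\geq8/m$ and $(m-1)\epsilon>8J$.

\smallskip
{\it Step 1: Normalisation.} Let $\nu_j=\max_dn_j(d)$, and choose $T$ such that $\nu_{T-1}$ is minimal among all $\nu_j$. Then $\nu_T>0$. For $j\leq T$ and $d\in\mathbb{Z}$, put
\[
\ell_j=(m-1)^{j-T}\nu_T,\qquad\omega(j,d)=n_j(d)/\ell_j.
\]
Call the point $(j,d)$ {\bf large} if $\omega(j,d)>m$. Call it {\bf rising} if $n_j(d)\geq n_{j-1}(d+i)$ for some $i\in I$. In the latter case, \eqref{ineq1} for $D=d+i$ gives $n_{j+1}(d+i-1)\geq(m-1)n_j(d)$. Since $1-i\in I$, the point $(j+1,d+i-1)$ is again rising. Iterating up to the index $T$, we find that
\begin{equation}\label{rising}
\omega(j,d)\leq1\quad\text{for every rising point $(j,d)$ with $j\leq T$.}
\end{equation}

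\smallskip
{\it Step 2: Four rules.} All points below have first coordinate at most $T$.
\begin{itemize}
\item[(R1)] If $(j,d)$ is large and $|d'-d|\leq w$, then $(j-1,d')$ is large. There is a large point with $j=T-3$, and there is none with $j\geq T-1$.
\item[(R2)] If $\omega(j,d)\geq\epsilon$ and $(j-2,d)$ is not large, then $\omega(j-1,d')\geq\omega(j,d)/(4J)$ for some $d'$ with $|d'-d|\leq w+1$.
\item[(R3)] If $j<T$, $\omega(j,d)\geq\epsilon$, $|D-d|\leq w$ and $(j-1,D)$ is not large, then $\omega(j+1,d')\geq\omega(j,d)/2$ for some $d'$ with $|d'-D|\leq1$.
\item[(R4)] Let $\omega(j,d)\geq\epsilon$, $|D-d|\leq w$ and $|D'-e|\leq w$. Assume that
\begin{itemize}
\item[(a)] $(j-2,e)$ is large and $D'\leq D-s$, or
\item[(b)] $j\leq T-6$, $(j+4,e)$ is large and $D'\geq D+s$.
\end{itemize}
Then there is a large point $(j-1,d')$ with $|d'-D|\leq2w+2$.
\end{itemize}

For (R1), a large point is not rising by \eqref{rising}. So $n_{j-1}(d+i)>n_j(d)>m\ell_{j-1}$ for all $i\in I$, which is the first claim. Next, \eqref{ineq2} gives $\nu_T\leq\nu_{T-2}+Jm\nu_{T-1}\leq2Jm\nu_{T-2}$, and \eqref{ineq1} gives $\nu_{T-3}\geq m\nu_{T-2}-\nu_{T-1}\geq(m-1)\nu_{T-2}$. Hence $\nu_{T-3}\geq\nu_T/(4J)>m\ell_{T-3}$. Finally, $\nu_{T-1}\leq\nu_T=\ell_T<m\ell_{T-1}$.

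For (R2) and (R3), note that $m/(m-1)^2\leq4/m\leq\epsilon/2$. Under the hypotheses of (R2), the inequality \eqref{ineq2} yields
\[
\omega(j,d)\leq\epsilon/2+2J\max_{|d'-d|\leq w+1}\omega(j-1,d').
\]
Under those of (R3), the inequality \eqref{ineq1} yields $\omega(j+1,D-1)\geq\omega(j,d)-\epsilon/2$.

For (R4), we apply Lemma \ref{lem count} at the index $j-1$. In case (a), take $E'=E$ and put $l=j-1$; we have $D'-D+1\leq-r$. In case (b), take $E'=\bS E$ and put $l=j+5$; we have
\[
\Ext^{D'-D+1}(E,\bS E)\cong\Ext^{D-D'-1}(E,E)^*=0.
\]
In both cases $l+1\leq T$ and $x_{l-1}(D')>m\ell_{l-1}$. Using Proposition \ref{prop serre} in case (b), the alternatives (ii) and (iii) of the lemma read
\[
4z_l(D')\geq m\,x_{l-1}(D')\qquad\text{and}\qquad4x_{l+1}(D')\geq m^2x_{l-1}(D').
\]
If the first holds, there is $d'=D'-i-i'$ with $i,i'\in I$ and
\[
n_l(d')\geq\tfrac{m}{8J}\,x_{l-1}(D')\geq n_{l-1}(d'+i').
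\]
Then $(l,d')$ is rising and $\omega(l,d')>1$, contrary to \eqref{rising}. If only the second holds, there is $d'\in D'-I$ with
\[
n_{l+1}(d')\geq\tfrac{m^2}{4J}\,x_{l-1}(D')\geq\tfrac m4\,x_{l-1}(D')>z_l(D')\geq n_l(d').
\]
Then $(l+1,d')$ is rising and $\omega(l+1,d')>1$, again contrary to \eqref{rising}. So (i) holds, that is, $4z_{j-1}(D)\geq m\,x_j(D)\geq m\epsilon\ell_j$. Thus some $d'\in D-(I+I)$ satisfies $\omega(j-1,d')\geq m(m-1)\epsilon/(8J)>m$. This proves (R4).

\smallskip
{\it Step 3: Going backwards.} Let $\lambda_j$ be the least $d$ for which $(j,d)$ is large, and put $\lambda_j=\infty$ if there is none. By (R1),
\[
\lambda_{j-1}+w\leq\lambda_j,\qquad\lambda_{T-3}<\infty,\qquad\lambda_{T-1}=\infty.
\]
Choose $d_T$ with $\omega(T,d_T)=1$. As long as $j>T-7$ and $d_j<\lambda_{j-2}-2$, use (R2) to choose $d_{j-1}$ with $|d_{j-1}-d_j|\leq w+1$ and $\omega(j-1,d_{j-1})\geq(4J)^{j-1-T}$. Let $j_0\geq T-7$ be the index at which this process ends. We claim that
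\begin{equation}\label{start}
\lambda_{j_0-2}-2\leq d_{j_0}<\lambda_{j_0-1}+w.
\end{equation}
The second inequality is clear if $j_0=T$. Otherwise it follows from $d_{j_0}\leq d_{j_0+1}+w+1$ and $d_{j_0+1}<\lambda_{j_0-1}-2$.

If the first inequality fails, then $j_0=T-7$. For $D=d_{j_0}-w$ we get
\[
D+2w+2<\lambda_{j_0-2}+w\leq\lambda_{j_0-1}\leq\lambda_{T-3}<\infty.
\]
So case (b) of (R4) applies with $(j,d)=(j_0,d_{j_0})$ and $D'=e=\lambda_{T-3}$. It gives $\lambda_{j_0-1}\leq D+2w+2$, a contradiction. This proves \eqref{start}.

\smallskip
{\it Step 4: Going forwards.} Put $\delta_j=2+(j-j_0)(s+3)$. For $j_0\leq j\leq T$ we have $\delta_j+s\leq8s+23\leq2w$. We show by induction that for each such $j$ there is $d$ with
\begin{equation}\label{invariant}
\omega(j,d)\geq(4J)^{-7}2^{j_0-j}\qquad\text{and}\qquad\lambda_{j-2}-\delta_j\leq d<\lambda_{j-1}+w,
\end{equation}
and that $\lambda_{j-1}$ is finite. For $j=j_0$, the point $d=d_{j_0}$ satisfies \eqref{invariant}.

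Let $d$ satisfy \eqref{invariant}. Then $\omega(j,d)\geq\epsilon$, and $e=\lambda_{j-2}$ is finite. Put $D'=e-w$ and $D=\max(D'+s,d-w)$. Then
\[
d-w\leq D\leq d+\delta_j+s-w\leq d+w.
\]
So case (a) of (R4) applies, and
\begin{equation}\label{front}
\lambda_{j-1}\leq D+2w+2\leq d+w+\delta_j+s+2<\infty.
\end{equation}
If $j<T$, put $D_1=\min(d+w,\lambda_{j-1}-1)$. Then $|D_1-d|\leq w$ by \eqref{invariant}, and $(j-1,D_1)$ is not large. By (R3) there is $d'$ with $|d'-D_1|\leq1$ and $\omega(j+1,d')\geq\omega(j,d)/2$. From \eqref{front} we get
\[
\lambda_{j-1}-\delta_{j+1}\leq d'\leq\lambda_{j-1}<\lambda_j+w.
\]
This is \eqref{invariant} for $j+1$. For $j=T$, the inequality \eqref{front} contradicts $\lambda_{T-1}=\infty$.

\smallskip
{\it Step 5: Positive degrees.} Suppose instead that $\Ext^n(E,E)=0$ for all $n\geq r$. The vanishing hypothesis was used only in the proof of (R4). That proof now applies with the condition $D'\geq D+s$ in (a) and the condition $D'\leq D-s$ in (b). Hence the function $(j,d)\mapsto\omega(j,-d)$ satisfies (R1)--(R4) as they are stated above. Steps 3 and 4 use only these rules and the existence of $d_T$, so they lead to the same contradiction.
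\end{proof}

\section{Excluding stable t-structures}\label{stable}

In view of Lemma \ref{lem stable}, it remains to deal with semiorthogonal decompositions. Here total dimensions suffice, and we only assume that $u:=\dim U=Jm\geq8$. For a non-zero object $E$, put $t_j=\dim N_j(E)$. By \eqref{helix},
\[
u\,t_j\leq t_{j-1}+t_{j+1}\qquad\text{and}\qquad t_{j-1}\leq u\,t_j+t_{j+1}.
\]
If $t_j\leq t_{j+1}$, then $t_{j+1}>0$ and $t_{j+2}\geq(u-1)t_{j+1}$. Since the $t_j$ are non-negative integers, there is therefore a least $j$ with $t_j\leq t_{j+1}$, and this inequality holds for all larger $j$. We call this index the {\bf position} $p(E)$ of $E$.

\begin{lemma}\label{lem position}
Let $E,E'\in\cT$ be non-zero with $p(E)\leq p(E')=p$. Then
\[
\dim\Ext^*(E,E')>\dim H^*\cA(\rho^pE,\rho^pE').
\]
In particular, $\Ext^*(E,E')\neq0$.
\end{lemma}

\begin{proof}
We may assume that $p=0$. Then $t_0\leq t_1$ and $t_{-1}\leq(u+1)t_1$, while $t'_0<t'_{-1}$ and $t'_{-2}\geq(u-1)t'_{-1}$. Put $\tau=t_1t'_{-1}>0$. Applying \eqref{les} to the two steps in the construction of $\cA$, we get
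\[
\dim H^*\cA(E,E')\leq t_0t_0'+t_{-1}t'_{-1}+2u\,t_0t'_{-1}\leq(3u+2)\tau.
\]
On the other hand, $\Hom^*(U\otimes N_1,N'_{-2})$ has dimension at least $u(u-1)\tau$. So \eqref{les} for $\cC$ gives $\dim\Ext^*(E,E')\geq(u^2-4u-2)\tau$. This exceeds $(3u+2)\tau$, because $u\geq8$.
\end{proof}

\begin{theorem}\label{thm stable}
Every stable t-structure in $\cT$ is trivial.
\end{theorem}

\begin{proof}
Let $(\cX,\cY)$ be a stable t-structure, and suppose that both classes are non-zero. Fix a non-zero $Y\in\cY$. Every non-zero $X\in\cX$ has $\Ext^*(X,Y)=0$, so $p(X)>p(Y)$ by Lemma \ref{lem position}. Hence there is a non-zero $X_0\in\cX$ of minimal position. Among the non-zero objects of $\cX$, choose $X$ with $\dim\Ext^*(X_0,X)$ minimal, and put $p=p(X)$.

As $\cT$ is saturated, the cohomological functor $E\mapsto H^0\cA(\rho^pE,\rho^pX)$ is represented by some $Z\in\cT$. Let $X_1\to Z$ be the truncation of $Z$ in $\cX$. Then
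\[
\Ext^*(E,X_1)\cong H^*\cA(\rho^pE,\rho^pX)\qquad\text{for all }E\in\cX.
\]
For $E=X$ the right hand side contains the identity, which is non-zero because it acts as the identity on $N_{p-1}(X)\oplus N_p(X)$. So $X_1\neq0$. For $E=X_0$, Lemma \ref{lem position} gives $\dim\Ext^*(X_0,X_1)<\dim\Ext^*(X_0,X)$. This contradicts the choice of $X$.
\end{proof}

Combining Theorems \ref{thm ext} and \ref{thm stable} with Lemma \ref{lem stable}, we obtain the following.

\begin{corollary}\label{cor trivial}
For $w$ and $m$ as in Theorem \ref{thm ext}, every t-structure and every co-t-structure in $\cT=D^b(A)$ is trivial.
\end{corollary}

\section{Connections with ordinary algebras and geometry}\label{connections}

In this section, $r$, $w$ and $m$ are as in Theorem \ref{thm ext}. We first place $\cT$ inside a category of a very simple kind.

\begin{proposition}\label{prop triple}
The category $\cT$ is an admissible subcategory of $H^0\cD$, where $\cD$ is a proper pretriangulated dg category with a full exceptional collection of length three.
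\end{proposition}

\begin{proof}
Write $W$ for the projection $\cA\times\cV\to\cV$, and put
\[
\cD=(\cA\times\cV)\langle W\to M_1\rangle\langle U\otimes W\to M_{-2}\rangle\cong(\cA\times\cV)\langle W\to M_1\oplus(U^*\otimes M_{-2})\rangle.
\]
The source of the adjoined map depends only on the second factor, and its target only on the first. So $\cD$ is a gluing of $\cV$ and $\cA$ in the sense of \cite[Section 4]{KL}. For the same reason, $\cA$ is a gluing of two copies of $\cV$. A gluing of pretriangulated dg categories is pretriangulated and has a semiorthogonal decomposition into the two pieces. Hence $H^0\cD$ has a full exceptional collection of length three.

Define a dg functor $\cC\to\cD$ by $(F,\psi)\mapsto(F,M_1F,\mathrm{id},\psi)$ on objects and by $(f,h)\mapsto(f,M_1f,0,h)$ on morphisms. It is injective on morphism complexes. The cokernel is the fibre of $\pm\mathrm{id}$ on $\Hom(M_1F,M_1F')$, which is acyclic. So $\cT$ embeds fully into $H^0\cD$, and the image is admissible because $\cT$ is saturated.
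\end{proof}

\begin{theorem}\label{thm geom}
There are a smooth projective variety $X$ and a finite dimensional algebra $\Lambda$ of finite global dimension such that $\cT$ is an admissible subcategory of $D^b(\coh(X))\simeq D^b(\fpmod(\Lambda))$. For every t-structure $(\cX,\cY)$ in this category and every $n\in\mathbb{Z}$, we have
\[
\cT\cap\cX[n]\cap\cY[n+r]=0.
\]
In particular, $\cT$ contains no non-zero object of any heart.
\end{theorem}

\begin{proof}
By Orlov's theorem \cite[Theorem 5.8]{O1}, a proper pretriangulated dg category with a full exceptional collection is quasi-equivalent to the subcategory generated by an exceptional collection of line bundles on a tower $X$ of projective bundles. Apply this to the category $\cD$ of Proposition \ref{prop triple}. A tower of projective bundles has a full strong exceptional collection of line bundles. This follows by induction from the projective bundle formula, after twisting each vector bundle by a sufficiently ample line bundle (see \cite{CM}). We take for $\Lambda$ the endomorphism algebra of this collection.

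Now let $E$ lie in $\cX[n]\cap\cY[n+r]$. Then $E[l]\in\cY[n]$ for all $l\leq-r$, so $\Ext^l(E,E)=0$ for these $l$. If $E\in\cT$, then $E=0$ by Theorem \ref{thm ext}.
\end{proof}

Thus every non-zero object of $\cT$ has two non-zero cohomology objects at least $r$ degrees apart, with respect to any bounded t-structure in $D^b(\fpmod(\Lambda))$. No such t-structure restricts to $\cT$, and none is glued along a recollement having $\cT$ as one of its outer terms. Theorem \ref{thm ext} also shows that $\cT$ contains no non-zero presilting object, and it has the following consequence for Morita theory.

\begin{corollary}\label{cor rings}
Let $B$ be a dg algebra with $H^*B\neq0$ whose category of perfect modules embeds fully into $\cT$. Then $H^nB\neq0$ for some $n\leq-r$ and for some $n\geq r$. In particular, $B$ is not an ordinary ring, and $A$ is Morita equivalent neither to a connective nor to a coconnective dg algebra.
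\end{corollary}

\begin{proof}
Apply Theorem \ref{thm ext} to the image of $B$.
\end{proof}

We return to the problem of restricting t-structures. The category $D(A)$ has non-trivial compactly generated t-structures, for instance the one generated by $A$, whose coaisle consists of the modules with cohomology in positive degrees. For a coherent ring this t-structure restricts to the bounded derived category, and \cite[Corollary 4.2]{MZ} describes all intermediate, compactly generated t-structures that do. For our graded algebra the situation is the opposite.

\begin{corollary}\label{cor restrict}
A compactly generated t-structure $(\mathbf{X},\mathbf{Y})$ in $D(A)$ restricts to $D^b(A)$ if and only if it is trivial.
\end{corollary}

\begin{proof}
Suppose that it restricts. By Corollary \ref{cor trivial}, either $D^b(A)\subseteq\mathbf{X}$ or $D^b(A)\subseteq\mathbf{Y}$. In the first case $\mathbf{X}$ contains all shifts of $A$, so $\mathbf{Y}=0$. In the second case the compact generators of $\mathbf{X}$ lie in $\mathbf{X}\cap\mathbf{Y}=0$, so $\mathbf{X}=0$. The converse is clear.
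\end{proof}

The following example shows that all of this can happen in the limit of a family of semisimple categories.

\begin{example}\label{ex family}
The interval $I$ has an even number of elements, so $U$ carries an acyclic differential $\partial$. Equip $A[t]$ with the $\Bbbk[t]$-linear derivation that acts as $t\partial$ on each of the three families of arrows. This is a dg algebra, free of finite rank over $\Bbbk[t]$. It is smooth over $\Bbbk[t]$, since the bimodule resolution in Lemma \ref{lem model} is functorial in $U$. Its fibre at $t=0$ is $A$. In every other fibre the non-trivial paths span a sum of tensor powers of an acyclic complex, so that fibre is quasi-isomorphic to $\Bbbk\times\Bbbk$.
\end{example}

\begin{remark}
The construction commutes with field extensions, so all results hold over every extension of $\Bbbk$. Consequently, the open substack of the moduli stack of objects of $\cT$ \cite{TV} defined by the vanishing of negative self-extensions has no point other than the zero object. The algebra necessarily depends on $r$, since a non-zero object of a proper category has self-extensions in only finitely many degrees. We have made no attempt to minimise $w$ and $m$.
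\end{remark}

\end{document}
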